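\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{idefinition}{Definition}
\newtheorem{iremark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill\nobreak$\Box$\par\bigbreak}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title{Mirimanoff primes and finite digamma values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $3^{p-1}\not\equiv 1 \pmod{p^2}$ for a positive proportion of the primes $p$. More generally, we prove that the mod $p$ analogue of the digamma function is irrational at every non-integral rational point.
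\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and earlier work}

A prime $p$ is a {\it Wieferich prime to the base $a$} if $a^{p-1}\equiv 1\pmod{p^2}$. The bases $2$ and $3$ come from the criteria of Wieferich (\cite{wieferich}) and Mirimanoff (\cite{mirimanoff}) for the first case of Fermat's Last Theorem. For $a=3$ one speaks of {\it Mirimanoff primes}, and only two are known, $11$ and $1006003$. Such primes are expected to be very rare, but it is an old problem to show, for a given base, that infinitely many primes are {\bf not} Wieferich primes. Silverman (\cite{silverman}) deduced this from the $abc$ conjecture. Under the same conjecture, Matsusaka and Seki (\cite{MS}) showed that the Fermat quotient $(a^{p-1}-1)/p$ cannot be congruent to one rational number for all large $p$.

Unconditional results are very recent. Matsusaka (\cite{matsusaka}) introduced a determinant method to produce a non-zero finite zeta value, and Bachmann (\cite{bachmann}) adapted it to show that there are infinitely many non-Wolstenholme primes, and infinitely many non-Wieferich primes to the base $2$. Ogarko (\cite{ogarko}) proved that the latter have lower density greater than $1/3$. Positive densities have also been obtained for non-Wolstenholme primes (\cite{quarter}) and for non-Wall--Sun--Sun primes (\cite{WSS}).

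\par\medskip
In this paper we solve the problem for the base $3$. The Fermat quotients of $2$ and $3$ are, up to rational factors, the values at $1/2$ and $1/3$ of a mod $p$ analogue of the digamma function, and we treat {\bf all} rational arguments of that function, with no exception. The proof uses no determinant. It rests on one explicit sequence of rational numbers, and its only deep ingredient is the prime number theorem for arithmetic progressions.

\subsection{Notations}

The letter $p$ always denotes a prime, $v_p$ is the $p$-adic valuation, and $\Z_{(p)}$ is the ring of rational numbers with $v_p\geq 0$. When $p$ is fixed, a {\it unit} is a unit of $\Z_{(p)}$ and $\equiv$ means congruence modulo $p\Z_{(p)}$. We write $q_p(a)=(a^{p-1}-1)/p$ and $(x)_n=x(x+1)\cdots(x+n-1)$. Euler's function is $\varphi$.

For a set $E$ of primes, $\vartheta_E(X)$ is the sum of $\log p$ over $p\in E$, $p\leq X$. The {\it lower density} of $E$ is $\liminf \#\{p\in E,\ p\leq X\}/\pi(X)$. It is at least $\liminf\vartheta_E(X)/X$.

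\subsection{Reminder about harmonic sums modulo $p$}

\begin{idefinition}
Let $p$ be odd and $x\in\Z_{(p)}$. Let $m\in\{1,\dots,p\}$ be congruent to $x$. The {\it finite digamma value} at $x$ is
$$\psi_p(x)=\sum_{j=1}^{m-1}\frac1j\ \in\F_p.$$
\end{idefinition}

Thus $\psi_p(1)=0$, and since $\sum_{j=1}^{p-1}1/j\equiv0$ we have
\begin{equation}\label{func}
\psi_p(x+1)=\psi_p(x)+\frac1x\quad\text{if $x$ is a unit},\qquad \psi_p(1-x)=\psi_p(x).
\end{equation}
If $p\equiv\pm1\pmod d$ and $d\geq 2$, then $\psi_p(1/d)=\sum_{j<p/d}1/j$. For $d=2,3,4,6$ these sums have classical evaluations (see \cite{lehmer}): for $p\geq5$,
\begin{equation}\label{lehmer}
\begin{aligned}
\psi_p(1/2)&\equiv-2q_p(2), &\qquad \psi_p(1/3)&\equiv-\tfrac32q_p(3),\\
\psi_p(1/4)&\equiv-3q_p(2), &\qquad \psi_p(1/6)&\equiv-\tfrac12q_p(432).
\end{aligned}
\end{equation}

For $s\in\Q$, the family $(\psi_p(s))_p$ defines an element $\psi_\cA(s)$ of the $\Q$-algebra $\cA=\prod_p\F_p/\bigoplus_p\F_p$, where the finite zeta values of Kaneko and Zagier live. An element of $\cA$ is called {\it irrational} if it is not in $\Q$.

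\subsection{Results}

\subsubsection{The base $3$}

\begin{itheorem}\label{three}
The set of primes $p$ such that $3^{p-1}\not\equiv1\pmod{p^2}$ has lower density at least $1/32$. The same holds, for every $r\in\Q$, for the set of $p$ such that $q_p(3)\not\equiv r\pmod p$.
\end{itheorem}

\subsubsection{All rational arguments}

For $0<\theta<1$ put
$$K(\theta)=\frac2\theta-\frac2{2-\theta}.$$
This is a decreasing function. For $d\geq3$, let $\Theta_d$ be the set of the $\varphi(d)$ fractions in $(0,1)$ with exact denominator $d$, and put
$$M(d)=\frac1{\varphi(d)}\sum_{\theta\in\Theta_d,\ \theta<1/2}\bigl(K(\theta)-K(1-\theta)\bigr)-\frac32,\qquad
\delta(d)=\frac{M(d)}{K(1/d)}.$$
We also put $\delta(2)=\delta(4)$.

\begin{itheorem}\label{main}
Let $s$ be a rational number with exact denominator $d\geq2$, and let $r\in\Q$. The set of primes $p$ such that $\psi_p(s)\not\equiv r\pmod p$ has lower density at least $\delta(d)$. Moreover $\delta(d)\geq 3/(40d)$.
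\end{itheorem}

\begin{iremark}
One finds $\delta(3)=1/32$, $\delta(4)=293/1440>0.2$ and $\delta(6)=927/2800>0.33$. By (\ref{lehmer}), these are lower bounds for the proportion of non-Wieferich primes to the bases $3$, $2$ and $432$. For the base $2$ we therefore get another proof of Bachmann's theorem, with a constant weaker than Ogarko's.
\end{iremark}

\subsubsection{Differences}

\begin{itheorem}\label{diff}
Let $s$ and $z$ be rational numbers with exact denominators $d$ and $e$, where $d>\exp(11e)$. For every $r\in\Q$, the set of primes $p$ such that $\psi_p(s)-\psi_p(z)\not\equiv r\pmod p$ has positive lower density.
\end{itheorem}

By (\ref{func}), $\psi_\cA$ induces a map $\Q/\Z\rightarrow\cA/\Q$. Theorems~\ref{main} and~\ref{diff} immediately give:

\begin{icorollary}
The element $\psi_\cA(s)$ is irrational if and only if $s\notin\Z$. All the fibers of the map $\psi_\cA:\Q/\Z\rightarrow\cA/\Q$ are finite.
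\end{icorollary}

\subsection{Method and plan}

We construct non-zero rational numbers $\lambda_n=a_nr+b_n$ of size $O(n)$ from the residues of a rational function $R_n$. This function has two blocks of zeros and two blocks of poles, which are exchanged by a reflection. Suppose that $\psi_p(s)\equiv r$. The position of the blocks modulo $p$ depends on the class of $p$ modulo $d$. If the blocks of poles overlap, then $p$ may occur in the denominators of the residues, but it cancels in $\lambda_n$. If instead the blocks of zeros meet, then $p$ divides $\lambda_n$. The second phenomenon concerns more primes than the size of $\lambda_n$ and the primes below $n$ can account for. Hence the congruence $\psi_p(s)\equiv r$ must often fail.

The principle of bounding a set of exceptional primes by the size of a non-zero number that they divide is also that of \cite{matsusaka}, \cite{bachmann} and \cite{ogarko}. Rational functions with a reflection symmetry are a standard tool for real irrationality (\cite{BR}), and the study of their residues prime by prime is in the style of \cite{chudnovsky} and \cite{zudilin}. A model for a single object in characteristic zero that carries information modulo all the primes of a long interval is given by Atkin's polynomials (\cite{KZ}). No result of these papers is used in the proofs.

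Section 2 defines $\lambda_n$ and studies it as a real number. Section 3 bounds its valuations. In Section 4 we add up these bounds and prove the theorems.

\subsection{Perspectives}

We do not reach an arbitrary base. The Fermat quotient $q_p(a)$ is proportional to $\sum_{u=1}^{a-1}\psi_p(u/a)$, which in general involves several digamma values, whereas our numbers $\lambda_n$ only see one value or one difference. The densities we find are also far from the expected density $1$.

\section{A sequence of linear forms}

\subsection{Construction}\label{construction}

By (\ref{func}), replacing a rational number $x$ by $x+1$ or $1-x$ changes $\psi_\cA(x)$ by a rational number, and it does not change the denominator of $x$. We may therefore normalize the arguments. In Sections 2 and 3 we fix rational numbers $r,s,z$ with
\begin{equation}\label{normal}
\tfrac12<s<1,\qquad \tfrac12\leq z\leq1,\qquad s\neq z.
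\end{equation}
We call $d$ and $e$ the denominators of $s$ and $z$. Note that neither $s+z$ nor $s-z$ is an integer. Theorems~\ref{three} and~\ref{main} only need the case $z=1$.

For $n\geq1$ we put
$$R_n(t)=\frac{\prod_{j=1}^n(t+j)(t+s-z+1-j)}{\prod_{j=0}^n(t+1-z-j)(t+s+j)}.$$

\begin{lemma}
We have
\begin{equation}\label{partial}
R_n(t)=\sum_{k=0}^nc_k\left(\frac1{t+1-z-k}-\frac1{t+s+k}\right),
\end{equation}
where
\begin{equation}\label{ck}
c_k=\frac{(z+k)_n\,(s)_k\,(1-s)_{n-k}}{k!\,(n-k)!\,(s+z-1+k)_{n+1}}
=\pm\binom nk\frac{(z+k)_n}{n!}\cdot\frac{(s+k-n)_n}{(s+z-1+k)_{n+1}}.
\end{equation}
Moreover, for $i=1,\dots,n$,
\begin{equation}\label{zeros}
\sum_{k=0}^nc_k\left(\frac1{z-1+k+i}+\frac1{s+k-i}\right)=0.
\end{equation}
\end{lemma}
\begin{pf}
The function $R_n$ vanishes at infinity. Its poles are the numbers $z-1+k$ and $-s-k$ for $0\leq k\leq n$, and they are simple because $s+z\notin\Z$. Using $(s+k-n)_n=(-1)^{n-k}(s)_k(1-s)_{n-k}$, we see that the residue at $z-1+k$ is $c_k$. The reflection $t\mapsto z-1-s-t$ leaves $R_n$ invariant and sends $z-1+k$ to $-s-k$, so the residue at $-s-k$ is $-c_k$. This gives (\ref{partial}). Equation (\ref{zeros}) says that $R_n(-i)=0$.
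\end{pf}

\begin{definition}
We put
$$h_k=\sum_{j=0}^{k-1}\left(\frac1{s+j}-\frac1{z+j}\right),\qquad \lambda_n=\sum_{k=0}^nc_k\,(r+h_k)\ \in\Q.$$
\end{definition}

From now on $n$ tends to infinity, and implied constants may depend on $r,s,z$.

\subsection{Size and non-vanishing}

\begin{prop}\label{real}
We have $\lambda_n=O(n)$, and $\lambda_n\neq0$ for all large $n$. Consequently,
\begin{equation}\label{product}
\sum_pv_p(\lambda_n)\log p=\log|\lambda_n|\leq \log n+O(1).
\end{equation}
\end{prop}
\begin{pf}
By (\ref{normal}) and (\ref{ck}), every $c_k$ is positive. We have
$$\frac{(z+k)_n}{(s+z-1+k)_{n+1}}=\frac{\Gamma(z+k+n)}{\Gamma(s+z+k+n)}\cdot\frac{\Gamma(s+z-1+k)}{\Gamma(z+k)},$$
so Stirling's formula gives, uniformly for $0\leq k\leq n$,
$$c_k\asymp n^{-s}(k+1)^{2s-2}(n-k+1)^{-s}.$$
In particular the $c_k$ are bounded. The sequence $(h_k)$ is strictly monotone and has a finite limit $h_\infty$. Hence $\lambda_n=O(n)$.

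If $r+h_\infty=0$, the numbers $r+h_k$ are non-zero and all have the same sign, so $\lambda_n\neq0$. Suppose that $r+h_\infty\neq0$. We have $\sum_kc_k\gg n^{-2s}\sum_{k\leq n}(k+1)^{2s-2}\gg n^{-1}$, while $c_k=O(n^{-2s})=o(n^{-1})$ for each fixed $k$. Therefore the weighted mean $\lambda_n/\sum_kc_k$ tends to $r+h_\infty$, and it is non-zero for large $n$.
\end{pf}

\section{The linear forms at a prime}

\subsection{Bounds valid for all primes}

Put $Q=de(2n+2)$ and $L_p=\lfloor\log Q/\log p\rfloor$. Each factor of $(s+z-1+k)_{n+1}$, and each of the numbers $s+j$, $z+j$ occurring in $h_k$, is a non-zero rational number with numerator at most $Q$. Its valuation is thus at most $L_p$. In particular $v_p(h_k)\geq-L_p$.

\begin{lemma}\label{crude}
If $p\nmid e$, then $v_p(c_k)\geq-L_p$. If $p\mid e$, then $v_p(c_k)\geq-(2v_p(e)+2)n-L_p$.
\end{lemma}
\begin{pf}
We use the second expression in (\ref{ck}), and we call $W$ its last fraction.

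If $v_p(d)>v_p(e)$, the $2n+1$ linear factors in $W$ all have valuation $-v_p(d)$, so $v_p(W)>0$. If $p\nmid de$, then for each $i\leq L_p$ at least $\lfloor n/p^i\rfloor$ factors of the numerator of $W$, and at most $\lfloor n/p^i\rfloor+1$ factors of its denominator, are divisible by $p^i$. Thus $v_p(W)\geq-L_p$. When $p\nmid e$, the binomial coefficient $(z+k)_n/n!$ lies in $\Z_{(p)}$, and the first assertion follows.

Let $p\mid e$. Then $v_p((z+k)_n/n!)\geq-nv_p(e)-n$. It remains to bound $v_p(W)$ when $v_p(d)\leq v_p(e)$. The numerator of $W$ then has valuation at least $-nv_p(e)$. The denominator has valuation at most $\sum_{1\leq i\leq L_p}(\lfloor n/p^i\rfloor+1)\leq n+L_p$. This gives the second assertion.
\end{pf}

Adding these bounds over the primes $p\leq\sqrt Q$, we get
\begin{equation}\label{small}
\sum_{p\leq\sqrt Q}v_p(\lambda_n)\log p\geq-4n\log e-O(\sqrt n\log n).
\end{equation}
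(Recall that $e$ is the denominator of $z$, so $\log e=0$ when $z=1$.)

\subsection{Singular primes}

In the rest of Section 3 we assume that $p>\sqrt Q$. We take $n$ large enough that such a $p$ is odd, that $r\in\Z_{(p)}$, and that $s$, $z$, $s-z$ and $s-z+1$ are units. We define integers $\mu$ and $m$ by
$$s+\mu\equiv0,\quad 1\leq\mu\leq p-1,\qquad\quad m\equiv s-z+1,\quad 2\leq m\leq p-1.$$
If $z=1$, then $m=p-\mu$. Since $L_p\leq1$, we have $v_p(c_k)\geq-1$ and $v_p(h_k)\geq-1$ for all $k$.

\begin{definition}
The prime $p$ is {\it singular} if $v_p(c_k)=-1$ for some $k$.
\end{definition}

Thus
\begin{equation}\label{medium}
v_p(\lambda_n)\geq-2\ \text{ in all cases},\qquad v_p(\lambda_n)\geq-1\ \text{ if $p$ is not singular}.
\end{equation}

\begin{lemma}\label{singular}
Assume that $z=1$, and let $n_0$ be the remainder of $n$ modulo $p$. If $p$ is singular, then $\mu\leq2\min(n_0,\,p-1-n_0)$.
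\end{lemma}
\begin{pf}
Let $k_0$ and $w$ be the remainders of $k$ and $\mu-k$ modulo $p$. The multiples of $p$ among the $s+k-i$, $1\leq i\leq n$, correspond to $i\equiv-w$. Those among the $s+k+i$, $0\leq i\leq n$, correspond to $i\equiv w$. Hence
$$v_p(c_k)\geq v_p\left(\binom nk\binom{n+k}k\right)+\left\lfloor\frac{n+w}p\right\rfloor-\left\lfloor\frac{n-w}p\right\rfloor-1.$$
Suppose that $v_p(c_k)<0$. The two integer parts are then equal, which means that $w\leq\min(n_0,p-1-n_0)$. The two binomial coefficients are prime to $p$, so $k_0\leq\min(n_0,p-1-n_0)$ by Lucas's theorem. Finally $k_0+w$ is non-negative and congruent to $\mu$, so $\mu\leq k_0+w$.
\end{pf}

\subsection{Large primes}

\subsubsection{The individual terms}

\begin{definition}
The prime $p$ is {\it large} if $z=1$ and $p>n$, or if $z<1$ and $p>5en$.
\end{definition}

If $z<1$ and $p$ is large, then $z+j$ is a unit for every integer $j$ with $|j|\leq4n$, because $0<|e(z+j)|<p$.

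\begin{lemma}\label{terms}
Let $p$ be large and $0\leq k\leq n$.
\begin{itemize}
\item[(i)] If $k\leq\mu$, then $h_k\in\Z_{(p)}$ and $\psi_p(s)-\psi_p(z)+h_k\equiv\psi_p(s+k)-\psi_p(z+k)$.
\item[(ii)] If $k>\mu$, then $h_k-1/(s+\mu)\in\Z_{(p)}$ and $v_p(c_k)\geq1$. In particular $c_k(r+h_k)\in\Z_{(p)}$.
\item[(iii)] We have $v_p(\lambda_n)\geq-1$, and $v_p(\lambda_n)\geq0$ if $p$ is not singular.
\end{itemize}
\end{lemma}
\begin{pf}
For $0\leq j<n$, the number $z+j$ is a unit, and so is $s+j$ unless $j=\mu$. With (\ref{func}), this gives (i) and the first assertion of (ii).

Let $k>\mu$, and consider the first expression in (\ref{ck}). The factorials are units, and $(s)_k$ contains the factor $s+\mu$. If $z<1$, the factors $s+z-1+j\equiv z+(j-1-\mu)$ of the denominator, $k\leq j\leq k+n$, are all units. If $z=1$, the only one that may fail to be a unit is $s+\mu+p$. If it occurs, it has valuation $1$, and $k+n\geq p$, so that $(1+k)_n$ contains the factor $p$. In all cases $v_p(c_k)\geq1$, which proves (ii).

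Point (iii) follows from (i) and (ii).
\end{pf}

The next two propositions improve (iii) by one when
\begin{equation}\label{hyp}
\psi_p(s)-\psi_p(z)\equiv r.
\end{equation}

\subsubsection{When the poles meet}

\begin{prop}\label{poles}
If $p$ is large and satisfies (\ref{hyp}), then $v_p(\lambda_n)\geq0$.
\end{prop}
\begin{pf}
Let $I$ be the set of $k$ such that $v_p(c_k)=-1$. By Lemma~\ref{terms}, every $k\in I$ satisfies $k\leq\mu$, and
\begin{equation}\label{plambda}
p\lambda_n\equiv\sum_{k\in I}pc_k\,(r+h_k).
\end{equation}
Let $k\in I$. By (\ref{ck}) there is $k'\in\{0,\dots,n\}$ with $s+z-1+k+k'\equiv0$, and it is unique since $n<p$. The poles of $R_n$ congruent to $t_1=z-1+k$ are then exactly $t_1$ and $t_2=-s-k'$. So we can write
$$R_n(t)=\frac{S(t)}{(t-t_1)(t-t_2)},$$
where $S$ is a quotient of two polynomials over $\Z_{(p)}$ whose denominator takes unit values at $t_1$ and $t_2$. Adding the two residues, we get
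$$c_k-c_{k'}=\frac{S(t_1)-S(t_2)}{t_1-t_2}\in\Z_{(p)}.$$
Hence $k\mapsto k'$ is an involution of $I$, and $pc_k\equiv pc_{k'}$.

On the other hand $\psi_p(s+k)=\psi_p(1-z-k')=\psi_p(z+k')$ by (\ref{func}). By (\ref{hyp}) and Lemma~\ref{terms}(i),
$$r+h_k\equiv\psi_p(z+k')-\psi_p(z+k).$$
The involution thus changes the sign of each term of (\ref{plambda}). As $p$ is odd, the sum is zero.
\end{pf}

\subsubsection{When the zeros meet}

\begin{prop}\label{gain}
Let $p$ be large and not singular. Assume that $m\leq2n+1$ and, if $z=1$, that $n+m/2<p$. If $p$ satisfies (\ref{hyp}), then $v_p(\lambda_n)\geq1$.
\end{prop}
\begin{pf}
Put $\epsilon_i=1$ for $i<m/2$, and $\epsilon_{m/2}=1/2$ if $m$ is even. Let
$$g_k=\sum_{1\leq i\leq m/2}\epsilon_i\left(\frac1{z-1+k+i}+\frac1{s+k-i}\right).$$
All the indices $i$ are at most $n$, so $\sum_kc_kg_k=0$ by (\ref{zeros}). Therefore
$$\lambda_n=\sum_{k=0}^nc_k\,(r+h_k-g_k),$$
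and we show that each term of this sum lies in $p\Z_{(p)}$.

Suppose first that $k\leq\mu$. The numbers $z-1+k+i$ for $1\leq i\leq m-1$ are units. This is clear if $z<1$, and for $z=1$ it follows from $k+m-1\leq\mu+m-1=p-1$. Since $s+k-i\equiv z-1+k+(m-i)$, we obtain
$$g_k\equiv\sum_{i=1}^{m-1}\frac1{z-1+k+i}\equiv\psi_p(s+k)-\psi_p(z+k)\equiv r+h_k.$$
As $c_k\in\Z_{(p)}$, the term lies in $p\Z_{(p)}$.

Suppose now that $k>\mu$. This forces $z=1$, since otherwise $s+\mu\equiv z+(m-1+\mu)$ would be a unit. The denominators $k+i$ in $g_k$ are units, because $k+i\leq n+m/2<p$. The denominator $s+k-i$ is congruent to the integer $k+m-i$, which lies strictly between $0$ and $2p$. So it is a unit unless $i=k-\mu$. This index does occur, with $\epsilon_i=1$, because $1\leq k-\mu<p-m/2-\mu=m/2$. Hence $g_k-1/(s+\mu)\in\Z_{(p)}$. By Lemma~\ref{terms}(ii) we have $r+h_k-g_k\in\Z_{(p)}$ and $c_k\in p\Z_{(p)}$, as required.
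\end{pf}

\begin{example}
Both phenomena are already visible for $n=2$, $s=2/3$, $z=1$. One finds $(c_0,c_1,c_2)=(3/20,\ 9/110,\ 45/308)$ and
$$\lambda_2=\frac{3\,(97r+33)}{2\cdot5\cdot7\cdot11}.$$
The congruence $97\psi_p(2/3)+33\equiv0$ holds for $p=5,7,11$, where the poles meet, and for $p=13$, where the zeros meet. For $p=11$ it says that $11$ is a Mirimanoff prime.
\end{example}

\section{Counting the primes}

Let $E$ be the set of primes for which (\ref{hyp}) fails or is not defined. We use the prime number theorem for arithmetic progressions in the following form. For a fixed bounded interval $J\subset[0,\infty)$ of length $|J|$ and a fixed invertible class modulo $D$, the sum of $\log p$ over the primes of that class with $p/n\in J$ is $n|J|/\varphi(D)+o(n)$.

\subsection{One digamma value}

In this subsection $z=1$ and $d\geq3$. As explained in \S\ref{construction}, we may assume (\ref{normal}).

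\subsubsection{Location of the primes}

For $p\nmid d$, let $\theta=\theta(p)$ be the unique element of $\Theta_d$ such that $\theta p-s\in\Z$. This defines a bijection between the invertible classes modulo $d$ and $\Theta_d$. For $p>\sqrt Q$ and $n$ large we have
$$\mu=\theta p-s,\qquad m=(1-\theta)p+s.$$
For $j\geq0$ put
$$J_j(\theta)=\left[\frac1{j+1-\theta/2},\ \frac1{j+\theta/2}\right].$$
The interval $J_0(\theta)$ has length $K(\theta)$, is contained in $(1,\infty)$, and shrinks when $\theta$ increases.

Let $p$ be singular and $j=\lfloor n/p\rfloor$. Lemma~\ref{singular} gives
\begin{equation}\label{where}
\frac n{j+1-\theta/2}\leq p\leq\frac{n+1}{j+\theta/2}.
\end{equation}
Up to a bounded number of primes for each $j$, this says that $p/n\in J_j(\theta)$.

The two inequalities required in Proposition~\ref{gain} hold as soon as
\begin{equation}\label{wheregain}
\frac{2n+1}{1+\theta}<p\leq\frac{2n}{1-\theta}.
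\end{equation}
Up to a bounded number of primes, this says that $p/n\in J_0(1-\theta)$.

\subsubsection{The primes below $n$}

\begin{lemma}\label{below}
We have $\sum_{p\leq n}v_p(\lambda_n)\log p\geq-\frac32n-o(n)$.
\end{lemma}
\begin{pf}
By (\ref{small}) and (\ref{medium}), it suffices to prove that the sum of $\log p$ over the singular primes $p\leq n$ is at most $n/2+o(n)$. For any fixed $j_0\geq1$, the primes with $\lfloor n/p\rfloor>j_0$ contribute $O(n/j_0)$. To the others we apply (\ref{where}). Letting $j_0$ grow, we see that the sum is at most
$$\frac n{\varphi(d)}\sum_{\theta\in\Theta_d}C(\theta)+o(n),\qquad
C(\theta)=\sum_{j\geq1}|J_j(\theta)|=2\int_0^1\frac{y\,(y^\theta-y^{2-\theta})}{1-y^2}\,dy.$$
Since $(1-y^\theta)(1-y^{1-\theta})\geq0$, we have $y^\theta+y^{1-\theta}\leq1+y$, and so
$$C(\theta)+C(1-\theta)=2\int_0^1\frac{y\,(y^\theta+y^{1-\theta})}{1+y}\,dy\leq1.$$
The set $\Theta_d$ is stable under $\theta\mapsto1-\theta$, so the mean of $C$ on it is at most $1/2$.
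\end{pf}

\subsubsection{The primes above $n$}

Write $J_0(1/d)=[\alpha,\beta]$. This interval contains $J_0(\theta)$ for every $\theta\in\Theta_d$, and $\beta-\alpha=K(1/d)$.

\begin{lemma}\label{above}
We have
$$\sum_{p>n}v_p(\lambda_n)\log p\geq\left(M(d)+\tfrac32\right)n-\bigl(\vartheta_E(\beta n)-\vartheta_E(\alpha n)\bigr)-o(n).$$
\end{lemma}
\begin{pf}
Let $G$ be the set of non-singular primes satisfying (\ref{wheregain}). They are all larger than $n$. If $\theta>1/2$, then $J_0(\theta)\subset J_0(1-\theta)$. By (\ref{where}) with $j=0$, the set $G$ contains all but a bounded number of the primes with $\theta(p)=\theta$ and $p/n\in J_0(1-\theta)\setminus J_0(\theta)$. Hence
$$\sum_{p\in G}\log p\geq\frac n{\varphi(d)}\sum_{\theta\in\Theta_d,\ \theta>1/2}\bigl(K(1-\theta)-K(\theta)\bigr)-o(n)=\left(M(d)+\tfrac32\right)n-o(n).$$

Let $p>n$. If $p\notin E$, Propositions~\ref{poles} and~\ref{gain} give $v_p(\lambda_n)\geq1$ for $p\in G$ and $v_p(\lambda_n)\geq0$ otherwise. If $p\in E$, Lemma~\ref{terms}(iii) shows that these bounds drop by at most $1$, and only when $p$ is singular or belongs to $G$. All but a bounded number of such primes lie in $(\alpha n,\beta n]$. The lemma follows.
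\end{pf}

\subsubsection{Proof of Theorem~\ref{main}}

Combining (\ref{product}) with Lemmas~\ref{below} and~\ref{above}, we obtain
$$\vartheta_E(\beta n)-\vartheta_E(\alpha n)\geq M(d)\,n-o(n).$$
Taking $n=\lfloor X/\beta\rfloor$ gives $\vartheta_E(X)-\vartheta_E(\alpha X/\beta)\geq M(d)X/\beta-o(X)$. We apply this to $X(\alpha/\beta)^i$ for $0\leq i<i_0$, add up, and let first $X$ and then $i_0$ tend to infinity. The result is
$$\liminf_{X\rightarrow\infty}\frac{\vartheta_E(X)}X\geq\frac{M(d)}{\beta-\alpha}=\delta(d).$$

It remains to bound $\delta(d)$. Every term of the sum defining $M(d)$ is positive, and we keep only the term $\theta=1/d$. For $d\geq3$ we have $K(1/d)=2d-\frac{2d}{2d-1}\geq2d-\frac65$ and $K(1-1/d)\leq K(2/3)=\frac32$. As $\varphi(d)\leq d-1$,
$$M(d)\geq\frac{2d-27/10}{d-1}-\frac32=\frac12-\frac7{10(d-1)}\geq\frac3{20}.$$
Since $K(1/d)<2d$, we get $\delta(d)\geq3/(40d)$.

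Finally, the case $d=2$ follows from the case $d=4$, because $\psi_p(1/2)\equiv\frac23\psi_p(1/4)$ by (\ref{lehmer}). This proves Theorem~\ref{main}.

\subsubsection{Proof of Theorem~\ref{three}}

We have $K(1/3)=24/5$ and $K(2/3)=3/2$, so $M(3)=3/20$ and $\delta(3)=1/32$. By (\ref{lehmer}), the congruence $q_p(3)\equiv r$ is equivalent to $\psi_p(1/3)\equiv-3r/2$. Theorem~\ref{three} is thus the case $s=1/3$ of Theorem~\ref{main}.

\subsection{Two digamma values: proof of Theorem~\ref{diff}}

The case $e=1$ is contained in Theorem~\ref{main}. We may therefore assume (\ref{normal}) with $z<1$. By (\ref{small}) and (\ref{medium}),
\begin{equation}\label{cost}
\sum_{p\leq5en}v_p(\lambda_n)\log p\geq-(4\log e+10e)\,n-o(n).
\end{equation}

Let $G$ be the set of primes $p>5en$ such that $m\leq2n+1$. These primes are not singular. Indeed, for $0\leq j\leq2n$ we have $s+z-1+j\equiv2z+m-2+j$, and $e(2z+m-2+j)$ is a positive integer smaller than $p$.

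Let $D$ be the denominator of $s-z$, so that $d/e\leq D\leq de$. For $p>5en$ and $n$ large we have $m=\theta p+s-z+1$, where $\theta$ runs through $\Theta_D$ as $p$ runs through the invertible classes modulo $D$. The condition $m\leq2n+1$ reads $p\leq2n/\theta+O(1)$. Hence
$$\sum_{p\in G}\log p\geq\Biggl(\frac{2D}{\varphi(D)}\sum_{\substack{1\leq u<D\\ (u,D)=1}}\frac1u-5e\Biggr)n-o(n)\geq(2\log D-5e)\,n-o(n).$$
For the last inequality, note that $D/\varphi(D)$ is the sum of the inverses of the positive integers all of whose prime factors divide $D$. Its product with the sum over $u$ is therefore at least $\sum_{u=1}^{D-1}1/u\geq\log D$.

The singular primes are at most $Q$, and the primes of $G$ are at most $2Dn+O(1)$. All of them are thus at most $3den$ for large $n$. As in the proof of Lemma~\ref{above}, Propositions~\ref{poles} and~\ref{gain} and Lemma~\ref{terms}(iii) give
$$\sum_{p>5en}v_p(\lambda_n)\log p\geq\sum_{p\in G}\log p-\vartheta_E(3den).$$
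Together with (\ref{product}) and (\ref{cost}), this yields
$$\vartheta_E(3den)\geq(2\log d-6\log e-15e)\,n-o(n).$$
The coefficient of $n$ is positive when $\log d>11e$. So $E$ has positive lower density, and Theorem~\ref{diff} is proved.

\end{document}
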